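# Suprema of Gaussian and Rademacher chaos of order two: a decomposition theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to universal constants, the expected supremum and all moments of an arbitrary Gaussian or Rademacher chaos process of order two. Every such process is the sum of a process controlled by generic chaining and a process dominated pointwise by a product of two suprema of linear processes. This is the analogue for chaos of the majorizing measure theorem and of the Bednorz–Latała theorem. As an application, every subgaussian random vector that satisfies the scalar Hanson–Wright inequality satisfies its Banach-space version, with no independence assumption.

## 1. Introduction

Throughout, $X$ is either the standard Gaussian vector $g$ or the vector $\varepsilon$ of independent symmetric signs in $\mathbb R^d$, and $X'$ is an independent copy of $X$. The letters $L,c$ denote positive universal constants, which may change between occurrences, and $\asymp$ is equivalence up to such constants. We write $|x|,|x|_1,|x|_\infty$ for the $\ell_2,\ell_1,\ell_\infty$ norms and $\|\cdot\|_p$ for the $L_p$ norm. The Hilbert–Schmidt, operator and trace norms carry the subscripts HS, op and tr.

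For a nonempty bounded set $T$ of real $d\times d$ matrices and $p\ge1$, put
$$S(T)=\mathbb E\sup_{A\in T}\langle AX,X'\rangle,\qquad M_p(T)=\Big\|\sup_{A\in T}|\langle AX,X'\rangle|\Big\|_p .$$
If $a_{ij}$ are vectors in a normed space and $T=\{(\varphi(a_{ij}))_{ij}:\|\varphi\|_*\le1\}$, then $M_p(T)=\|\sum a_{ij}X_iX_j'\|_p$. By decoupling [dPG], this also covers centered quadratic forms.

### 1.1. What was known

Adamczak, Latała and Meller [ALM] conjectured a two-sided formula for the moments of Banach-space-valued Gaussian quadratic forms, and proved it up to logarithmic factors. The conjecture was proved by Bednorz, Martynek and Meller [BMM1]. Zhao [Z] proved it in all orders and for more general variables.

These formulas contain $M_1(T)$ as a term and do not evaluate it. Two-sided estimates of $M_1(T)$ were available in special settings, such as $L_r$ spaces with constants depending on $r$ [ALM].

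For linear processes, the corresponding problem is solved by Talagrand's majorizing measure theorem [T1] and by the Bednorz–Latała theorem [BL]. For chaos, the following two upper bounds are classical [T2; T3, Section 15.1].

**Chaining.** Let $N_n=2^{2^n}$ and
$$\gamma_\alpha(T,\|\cdot\|)=\inf\sup_{t\in T}\sum_{n\ge0}2^{n/\alpha}\operatorname{dist}(t,S_n),$$
where the infimum is over subsets $S_n$ of the ambient space with $|S_0|=1$ and $|S_n|\le N_n$. Then
$$S(T)\le L\big(\gamma_2(T,\mathrm{HS})+\gamma_1(T,\mathrm{op})\big).\tag{1}$$

**Product domination.** For a bounded symmetric set $U\subset\mathbb R^d$, let $\|x\|_U=\sup_{u\in U}\langle u,x\rangle$, $w(U)=\mathbb E\|X\|_U$ and
$$\mathcal P(U)=\{A:\ |\langle Ax,y\rangle|\le\|x\|_U\|y\|_U\ \text{ for all }x,y\}.$$
Then
$$S(\mathcal P(U))\le w(U)^2.\tag{2}$$

Neither bound can be reversed. The operator-norm unit ball has $S\le d$, while its $\gamma_2$ functional for HS is of order $d^{3/2}$. The set $\{\pm I\}$ has $S\asymp\sqrt d$, while $I\in\mathcal P(U)$ forces $w(U)^2\ge cd$.

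A further upper bound, for matrices of the form $B^{\mathsf T}B$, is due to Krahmer, Mendelson and Rauhut [KMR]. The principal lower bounds valid for every $T$ are Gaussian minorations of Sudakov type, in terms of covering numbers:
$$a\log^{1/4}N(T,\mathrm{HS},a)\le LS(T),\qquad a\log^{1/2}N(T,\mathrm{op},a)\le LS(T).$$
The first is due to Talagrand [T2], who has sharper estimates when $T$ is small in operator norm. The second is due to Bednorz, Martynek and Meller [BMM2]. Talagrand raises the question of the most general way to bound a chaos process in [T3, Section 15.1]. To my knowledge, no characterization was known in either the Gaussian or the Rademacher case.

### 1.2. Results

We show that (1) and (2) together are always sharp.

**Theorem 1.** *For $X=g$ and for $X=\varepsilon$, and every nonempty bounded $T$,*
$$S(T)\asymp\inf\Big\{\gamma_2(T_1,\mathrm{HS})+\gamma_1(T_1,\mathrm{op})+w(U)^2:\ T\subset T_1+\mathcal P(U)\Big\}.$$

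For $X=g$ we have $w(U)\asymp\gamma_2(U,|\cdot|)$, so the right side is purely geometric. For $X=\varepsilon$, the quantity $w(U)$ is described by [BL].

The next theorem treats all moments by a formula containing no expectations. For $q\ge1$, a matrix $B$ and a vector $u$, let
$$\|B\|_{(q)}=\sqrt q\,\|B\|_{\rm HS}+q\|B\|_{\rm op},\qquad \|u\|_{(q)}=\sqrt q\,|u|.$$
Put $p_k=p+\log k$ for $k\ge1$. A *$p$-certificate* is a sequence of matrices $B_k$ and a sequence of vectors $u_k$ such that
$$\|B_k\|_{(p_k)}\le1,\qquad\|u_k\|_{(p_k)}\le1 .$$
It defines the seminorm
$$[x]=\sup_k|\langle u_k,x\rangle|\quad\text{if }X=g,\qquad [x]=\max\Big(|x|_\infty,\ \sup_k|\langle u_k,x\rangle|\Big)\quad\text{if }X=\varepsilon .$$
Let $\Gamma_p(T)$ be the infimum of all $M>0$ for which there is a $p$-certificate such that every $A\in T$ can be written as
$$A=M\Big(\sum_k\lambda_kB_k+R\Big),\qquad\sum_k|\lambda_k|\le1,\qquad|\langle Rx,y\rangle|\le[x][y]\ \text{ for all }x,y.\tag{3}$$

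**Theorem 2.** *For $X=g$ and for $X=\varepsilon$, every nonempty bounded $T$ and every $p\ge1$,*
$$M_p(T)\asymp\Gamma_p(T).$$

Thus every valid moment bound for such a vector-valued chaos follows, up to a constant, from a union bound over scalar linear and bilinear forms. In particular, it transfers to any random vector that obeys the same scalar bounds.

**Corollary 3.** *Let $\xi$ be a random vector in $\mathbb R^d$ such that, for all vectors $u$, matrices $B$ and $q\ge1$,*
$$\mathbb E\langle u,\xi\rangle^2\le\alpha^2|u|^2,\qquad\big\|\langle B\xi,\xi\rangle-\mathbb E\langle B\xi,\xi\rangle\big\|_q\le\alpha^2\|B\|_{(q)}.\tag{4}$$
*Then for all $a_{ij}$ in any normed space and all $p\ge1$,*
$$\Big\|\sum_{i,j}a_{ij}(\xi_i\xi_j-\mathbb E\xi_i\xi_j)\Big\|_p\le L\alpha^2\Big\|\sum_{i,j}a_{ij}g_ig_j'\Big\|_p .$$
*If moreover $|\xi|_\infty\le\alpha$ almost surely, then $g_ig_j'$ may be replaced by $\varepsilon_i\varepsilon_j'$.*

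In [ALM] the Gaussian comparison is obtained for independent subgaussian coordinates and for Lipschitz images of $g$. Condition (4) holds, for example, for every centered vector with the convex concentration property [A].

Chaining alone cannot give Corollary 3. A matrix $G$ with independent standard Gaussian entries satisfies $\|\operatorname{tr}(BG)\|_q\le\|B\|_{(q)}$. Yet the expected supremum of $\operatorname{tr}(BG)$ over the operator-norm unit ball is of order $d^{3/2}$ rather than $d$.

### 1.3. The two steps of the proof

The trace norm links the two parts of the decomposition. First we extract the chaining part.

**Theorem 4.** *Let $T$ be finite and $p\ge1$. There are matrix-valued maps $H_n$ on $T$, $n\ge0$, which vanish when $2^{n+1}\le p$ and for all large $n$, such that $|H_n(T)|\le N_{n+3}$ and, for every $A\in T$,*
$$\sum_n\|H_n(A)\|_{(2^n)}\le LM_p(T),\qquad\Big\|A-\sum_nH_n(A)\Big\|_{\rm tr}\le LM_p(T).$$

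Then we show that product domination is sharp for what remains.

**Theorem 5.** *Let $T$ be finite, $p\ge1$ and $\tau=\max_{A\in T}\|A\|_{\rm tr}$. There is a bounded symmetric $U\subset\mathbb R^d$ with $\mathbb E\|X\|_U^p\le1$ such that*
$$|\langle Ax,y\rangle|\le L\,(M_p(T)+\tau)\,\|x\|_U\|y\|_U\qquad(A\in T,\ x,y\in\mathbb R^d).$$

For Theorem 4 we apply the linear theory conditionally on $X$, and then pass from random distances to deterministic distances modulo low rank. Making such a passage through a fixed measure and a convexity argument goes back to Fernique and Talagrand; see [T3] and Bednorz–Martynek [BM].

Theorem 5 plays the role that the Giné–Zinn inequality plays for empirical processes. We prove that replacing the independent pair $(X,X')$ by an arbitrary coupling costs only a constant factor and the trace norm, and then apply Kantorovich duality. The log-concave conditional laws used for this are those constructed by Hua, Song and Tudose [HST] in their solution of Talagrand's convexity problem. We prove the version we need.

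## 2. Tools

We use (1) and the following known results.

**(K1) Khinchin–Kahane and Hanson–Wright inequalities** [dPG, RV]. For $q\ge1$ and $t>0$,
$$\|\langle u,X\rangle\|_q\le L\|u\|_{(q)},\qquad c\|B\|_{\rm HS}\le\|\langle BX,X'\rangle\|_q\le L\|B\|_{(q)},$$
$$\mathbb P\big(|\langle QX,X\rangle-\operatorname{tr}Q|>t\big)\le2\exp\Big(-c\min\Big\{\frac{t^2}{\|Q\|_{\rm HS}^2},\frac t{\|Q\|_{\rm op}}\Big\}\Big).$$

**(K2) Majorizing measure and Bednorz–Latała theorems** [T1, BL]. Let $(u^i)$ be a finite family of vectors and $b=\mathbb E\max_i|\langle u^i,X\rangle|$. There are decompositions $u^i=v^i+z^i$ and vectors $v^i_n$ such that
$$|z^i|_1+\sum_{n\ge0}2^{n/2}|v^i-v^i_n|\le Lb\quad\text{for every }i.$$
Here $v_n^i$ takes at most $N_n$ values as $i$ varies, $v^i_n=v^i$ for large $n$, and $z^i=0$ if $X=g$.

**(K3) Moments of linear forms** [MS, H]. For $p\ge1$, every vector $u$ can be written as $v+z$ with $\sqrt p\,|v|+|z|_1\le L\|\langle u,X\rangle\|_p$, where $z=0$ if $X=g$.

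**(K4) Log-concavity.** Call a random vector $Z$ *strongly log-concave* if it has a density $e^{-|z|^2/2-V(z)}$ with $V$ convex and valued in $(-\infty,\infty]$. Then $\operatorname{Cov}Z\preceq I$ [BrL]. If $K$ is closed, convex and symmetric and $\theta=\mathbb P(Z\in K)>1/2$, then by Borell's lemma [B],
$$\mathbb P(Z\notin tK)\le\big((1-\theta)/\theta\big)^{(t+1)/2}\qquad(t\ge1).$$

**(K5) Kantorovich duality** [V, Theorem 1.3]. Let $C\ge0$ be continuous on $\mathbb R^d\times\mathbb R^d$. The infimum of $\int C\,d\pi$ over couplings $\pi$ of a law $\nu$ with itself equals the supremum of $\int(\varphi+\psi)\,d\nu$ over bounded continuous $\varphi,\psi$ with $\varphi(x)+\psi(y)\le C(x,y)$.

Let $s_1(B)\ge s_2(B)\ge\dots$ be the singular values of $B$. Let $z_1^*\ge z_2^*\ge\dots$ be the absolute values of the coordinates of $z$ in nonincreasing order. Both sequences are extended by zeros. Define
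$$\delta_k(B)=\Big(\sum_{i>k}s_i(B)^2\Big)^{1/2},\qquad\rho_k(z)=\Big(\sum_{i>k}(z_i^*)^2\Big)^{1/2}.$$
These are the HS distance to the matrices of rank at most $k$, and the Euclidean distance to the vectors with at most $k$ nonzero coordinates. Hence $\delta_{k+l}(A+B)\le\delta_k(A)+\delta_l(B)$, and likewise for $\rho$. Since $\rho_{2^n}(z)\le\sum_{j\ge n}2^{j/2}z^*_{2^j}$, we also have
$$\sum_{n\ge0}2^{n/2}\rho_{2^n}(z)\le L\sum_{j\ge0}2^jz^*_{2^j}\le L|z|_1.\tag{5}$$

Note that $\|\cdot\|_{(tq)}\le t\|\cdot\|_{(q)}$ for $t\ge1$.

**Lemma 6.** *If $\|Y_k\|_q\le q/p_k$ for all $k$ and all $q\ge p_k$, then $\|\sup_k|Y_k|\|_{2p}\le L$.*

*Proof.* For $t\ge2$, Markov's inequality with $q=tp_k$ gives $\mathbb P(|Y_k|>et)\le e^{-tp}k^{-t}$. Thus $\mathbb P(\sup_k|Y_k|>et)\le2e^{-tp}$. Integrate in $t$. ∎

**Lemma 7.** *For each $n\ge0$ with $2^{n+1}>p$, let $\mathcal H_n$ be a set of at most $N_{n+3}$ matrices. There is a sequence $(B_k)$ with $\|B_k\|_{(p_k)}\le1$ such that each $H\in\mathcal H_n$ equals $18\|H\|_{(2^n)}B_k$ for some $k$. The same holds for vectors.*

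*Proof.* List the elements $H/(18\|H\|_{(2^n)})$ in order of increasing $n$, with $0/0=0$, padding by zeros if necessary. An element of level $n$ receives an index $k\le N_{n+4}$. Therefore $p_k\le2^{n+1}+2^{n+4}=18\cdot2^n$. ∎

## 3. A small-ball estimate

**Lemma 8.** *There is a universal integer $\kappa\ge1$ such that, for every matrix $B$ and every integer $l\ge1$,*
$$\mathbb P\big(\rho_l(BX)<\tfrac14\delta_{\kappa l}(B)\big)\le4^{-l}.$$

*Proof.* Fix an integer $k\ge1$.

*Step 1.* We claim that for every matrix $C$,
$$\mathbb P\big(|CX|^2<\tfrac12\delta_k(C)^2\big)\le2e^{-ck}.\tag{6}$$
We may assume $\delta_k(C)>0$. Let $Q$ be obtained from $C^{\mathsf T}C$ by truncating its eigenvalues at $s_k(C)^2$. Then $|CX|^2\ge\langle QX,X\rangle$, and
$$\operatorname{tr}Q=k\|Q\|_{\rm op}+\delta_k(C)^2,\qquad\|Q\|_{\rm HS}^2\le\|Q\|_{\rm op}\operatorname{tr}Q.$$
So (K1) with $t=\frac12\operatorname{tr}Q$ gives (6).

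*Step 2.* Let $P$ be a diagonal matrix, independent of $X$, whose diagonal entries are independent and uniform on $\{0,1\}$. We claim that
$$\mathbb P\big(\delta_k(PB)^2<\tfrac18\delta_{8k}(B)^2\big)\le e^{-k}.\tag{7}$$
We may assume $\delta_{8k}(B)>0$. Truncate the singular values of $B$ at $s=s_{8k}(B)$. The result has the form $\tilde B=BJ$ with $\|J\|_{\rm op}\le1$, and
$$\|\tilde B\|_{\rm op}=s,\qquad h:=\|\tilde B\|_{\rm HS}^2=8ks^2+\delta_{8k}(B)^2.$$
The squared row norms of $\tilde B$ are at most $s^2$ and sum to $h$. By Hoeffding's inequality, $\|P\tilde B\|_{\rm HS}^2\ge h/4$ outside an event of probability at most $e^{-h/(8s^2)}\le e^{-k}$. Outside that event,
$$\delta_k(PB)^2\ge\delta_k(P\tilde B)^2\ge h/4-ks^2\ge h/8.$$
This proves (7).

*Step 3.* Applying (6) conditionally to $C=PB$ and using (7), we get
$$\mathbb P\big(|PBX|<\tfrac14\delta_{8k}(B)\big)\le3e^{-ck}.$$
Given $X$, with probability at least $2^{-l}$ the matrix $P$ deletes the $l$ coordinates of $BX$ that are largest in absolute value. In that case $|PBX|\le\rho_l(BX)$. Hence
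$$\mathbb P\big(\rho_l(BX)<\tfrac14\delta_{8k}(B)\big)\le3\cdot2^le^{-ck}.$$
Take $k=k_0l$ with $k_0=\lceil c^{-1}\log24\rceil$, and $\kappa=8k_0$. ∎

## 4. Chaining modulo low rank

Put $m_n=\kappa2^{n+2}$.

**Proposition 9.** *Let $T$ be finite and $p\ge1$. There are maps $\pi_n:T\to T\cup\{0\}$ with $|\pi_n(T)|\le2N_n^2$, such that $\pi_n=0$ when $2^n\le p$, $\pi_nA=A$ for large $n$, and*
$$\sum_{n\ge0}2^{n/2}\delta_{m_n}(A-\pi_nA)\le LM_p(T)\qquad(A\in T).$$

*Proof.* We may assume $T\ne\{0\}$. Let $\sigma=\max_T\|A\|_{\rm HS}$, so that $\sigma\le LM_1(T)$ by (K1). Put
$$\eta_n=N_n^{-2},\qquad\partial_n(A,B)=\delta_{m_n/2}(A-B).$$
For a probability measure $\mu$ on $T$ define
$$r_n^\mu(A)=\min\big\{r\ge0:\ \mu\{B:\partial_n(A,B)\le r\}\ge\eta_n\big\},\qquad\Phi_\mu(A)=\sum_n2^{n/2}r_n^\mu(A).$$
We have $r_n^\mu\le2\sigma$, and $r_n^\mu=0$ once $m_n\ge2d$.

*Step 1: an averaged bound.* We show that, with a universal constant $L_0$, every $\mu$ satisfies
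$$\int\Phi_\mu\,d\mu\le L_0M_1(T).\tag{8}$$

Fix $x\in\mathbb R^d$ and let $b(x)=\mathbb E\max_T|\langle Ax,X'\rangle|$. Apply (K2) to the family $(Ax)_{A\in T}$, and set
$$f_n(A)=|v^A-v_n^A|+\rho_{2^n}(z^A).$$
By (5), $\sum_n2^{n/2}f_n(A)\le Lb(x)$. Define
$$C_n(A)=\{B\in T:\ v_n^B=v_n^A,\ f_n(B)\le f_n(A)\}.$$
For $B\in C_n(A)$,
$$\rho_{2^{n+1}}((A-B)x)\le f_n(A)+f_n(B)\le2f_n(A).\tag{9}$$

We claim that
$$\mu\{A:\mu(C_n(A))<2\eta_n\}\le2\eta_nN_n=2/N_n.\tag{10}$$
Indeed, the map $A\mapsto v_n^A$ has at most $N_n$ fibers. In a given fiber, among the points with $\mu(C_n(A))<2\eta_n$, choose one, $A^*$, with the largest $f_n$. All these points lie in $C_n(A^*)$, so their total mass is less than $2\eta_n$.

Next let
$$E_n(x)=\big\{(A,B):\ \rho_{2^{n+1}}((A-B)x)<\tfrac14\partial_n(A,B)\big\}.$$
Suppose that $\mu(C_n(A))\ge2\eta_n$ and $\mu\{B:(A,B)\in E_n(x)\}\le\eta_n$. Then by (9), $\partial_n(A,B)\le8f_n(A)$ for a set of $B$ of mass at least $\eta_n$. Thus $r_n^\mu(A)\le8f_n(A)$.

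For all other $A$ we use $r_n^\mu(A)\le2\sigma$, and bound their mass by (10) and Markov's inequality. This gives, for every $x$,
$$\int\Phi_\mu\,d\mu\le Lb(x)+2\sigma\sum_n2^{n/2}\Big(\frac2{N_n}+\frac{(\mu\otimes\mu)(E_n(x))}{\eta_n}\Big).$$
Now take the expectation with $x=X$. We have $\mathbb Eb(X)=M_1(T)$. Lemma 8 with $l=2^{n+1}$ gives $\mathbb E(\mu\otimes\mu)(E_n(X))\le\eta_n^2$. This proves (8).

*Step 2: a uniform bound.* The convex hull of the functions $\Phi_\mu$ meets the open convex set $\{\phi\in\mathbb R^T:\max\phi<2L_0M_1(T)\}$. Otherwise some nonzero linear functional would separate the two sets. It would be nonnegative, so we could normalize it to a probability measure $\mu$. Then $\int\Phi_\mu\,d\mu\ge2L_0M_1(T)$, contradicting (8).

So there are finitely many measures $\mu_j$ and weights $t_j\ge0$ with sum one such that $r_n:=\sum_jt_jr_n^{\mu_j}$ satisfies
$$\sum_n2^{n/2}r_n(A)\le2L_0M_1(T)\qquad(A\in T).\tag{11}$$
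Let $\nu=\sum_jt_j\mu_j$ and $\mathcal B_n(A)=\{B\in T:\partial_n(A,B)\le2r_n(A)\}$. The indices $j$ with $r_n^{\mu_j}(A)\le2r_n(A)$ have total weight at least $1/2$. Hence $\nu(\mathcal B_n(A))\ge\eta_n/2$.

Fix $n$ and go through $T$ in order of nondecreasing $r_n$. Select $A$ whenever $\mathcal B_n(A)$ is disjoint from the sets belonging to the points already selected. At most $2/\eta_n=2N_n^2$ points are selected. For every $A$ there is a selected point $\pi_nA$ with $r_n(\pi_nA)\le r_n(A)$ and $\mathcal B_n(A)\cap\mathcal B_n(\pi_nA)\ne\emptyset$. Consequently
$$\delta_{m_n}(A-\pi_nA)\le4r_n(A).$$
By (11), these maps satisfy the required bound on the sum.

*Step 3: the first and last levels.* When $2^n>p$ and $N_n\ge|T|$, replace $\pi_n$ by the identity. When $2^n\le p$, replace $\pi_n$ by $0$. It remains to bound the cost of the second change.

By (K3) and (5), every vector $u$ satisfies
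$$\sum_{2^n\le p}2^{n/2}\rho_{2^n}(u)\le L\|\langle u,X'\rangle\|_p.$$
Lemma 8 gives $\delta_{m_n}(A)\le\delta_{\kappa2^n}(A)\le8\,\mathbb E\rho_{2^n}(AX)$. Taking $u=AX$ and using Jensen's inequality, we obtain
$$\sum_{2^n\le p}2^{n/2}\delta_{m_n}(A)\le L\|\langle AX,X'\rangle\|_p\le LM_p(T).\qquad∎$$

**Proof of Theorem 4.** Fix $A\in T$ and put
$$e_n=\delta_{m_n}(A-\pi_nA),\qquad\Delta_n=\pi_{n+1}A-\pi_nA.$$
Then $\delta_{3m_n}(\Delta_n)\le e_n+e_{n+1}$.

Let $H_n=H_n(A)$ be obtained from $\Delta_n$ by replacing its $4m_n$ largest singular values by zero. We use a fixed singular value decomposition for each matrix, so that $H_n$ depends only on $\Delta_n$. Therefore $|H_n(T)|\le4N_n^6\le N_{n+3}$. Also $H_n=0$ when $2^{n+1}\le p$ and for large $n$. Moreover,
$$\operatorname{rank}(\Delta_n-H_n)\le4m_n,\qquad\|H_n\|_{\rm HS}\le e_n+e_{n+1},$$
$$\|H_n\|_{\rm op}=s_{4m_n+1}(\Delta_n)\le\frac{\delta_{3m_n}(\Delta_n)}{\sqrt{m_n}}\le\frac{e_n+e_{n+1}}{\sqrt{m_n}}.$$
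Hence $\sum_n\|H_n\|_{(2^n)}\le L\sum_n2^{n/2}e_n\le LM_p(T)$.

Let $R=A-\sum_nH_n$. Since $\pi_0=0$, for every $n$ we have
$$R=(A-\pi_nA)+\sum_{j<n}(\Delta_j-H_j)-\sum_{j\ge n}H_j.$$
The middle sum has rank at most $4m_n$, so
$$\delta_{5m_n}(R)\le3\sum_{j\ge n}e_j.$$
Also $\|R\|_{\rm HS}\le\|A\|_{\rm HS}+2\sum_je_j\le LM_p(T)$. Split the singular values of $R$ into the index blocks $[1,5m_0]$ and $(5m_n,5m_{n+1}]$, and apply Cauchy–Schwarz on each block:
$$\|R\|_{\rm tr}\le\sqrt{5m_0}\,\|R\|_{\rm HS}+\sum_n\sqrt{5m_n}\,\delta_{5m_n}(R)\le LM_p(T)+L\sum_j2^{j/2}e_j\le LM_p(T).\qquad∎$$

## 5. Arbitrary couplings and product domination

For integrable random vectors, write $W\preceq_{\rm cx}Z$ if $\mathbb Ef(W)\le\mathbb Ef(Z)$ for every real-valued convex $f$. A supremum of indefinite quadratic forms need not be convex. The next lemma shows that it respects this order up to a trace-norm error, provided $Z$ is strongly log-concave.

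**Lemma 10.** *Let $Z$ be strongly log-concave and $W\preceq_{\rm cx}Z$. Let $\mathcal S$ be a finite set of matrices of trace norm at most $\tau$, and let $G(z)=\max_{Q\in\mathcal S}|\langle Qz,z\rangle|$. Then for $p\ge1$,*
$$\|G(W)\|_p\le\|G(Z)\|_p+\tau.$$

*Proof.* The conditional expectations of $W$ along increasing finite $\sigma$-fields generating $\sigma(W)$ are also $\preceq_{\rm cx}Z$, and they converge to $W$ almost surely. By Fatou's lemma, we may therefore assume that $W$ takes finitely many values $w_i$, with probabilities $a_i>0$.

For a parameter $\zeta=(\theta_i,b_i)_i$, let $\ell_i(z)=\langle\theta_i,z\rangle+b_i$ and
$$\Psi(\zeta)=\mathbb E\log\sum_ie^{\ell_i(Z)}-\sum_ia_i\ell_i(w_i).$$
This function is continuously differentiable, and
$$\Psi(\zeta)\ge\mathbb E\max_i\ell_i(Z)-\mathbb E\max_i\ell_i(W)\ge0.$$
For $\eta>0$, let $\zeta$ minimize $\Psi(\zeta)+\eta|\zeta|^2$. Then $\eta|\zeta|^2\le\Psi(0)$, so
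$$|\nabla\Psi(\zeta)|=2\eta|\zeta|\le2\sqrt{\eta\Psi(0)}.\tag{12}$$

For this $\zeta$, put
$$q_i=\frac{e^{\ell_i}}{\sum_je^{\ell_j}},\qquad a_i'=\mathbb Eq_i(Z).$$
Let $\nu_i$ be the probability measure with density $q_i/a_i'$ with respect to the law of $Z$. Denote its mean by $w_i'$ and its covariance by $\Sigma_i$. The mixture $\sum_ia_i'\nu_i$ is the law of $Z$.

The partial derivatives of $\Psi$ in $b_i$ and $\theta_i$ are $a_i'-a_i$ and $a_i'w_i'-a_iw_i$. By (12), $a_i'\to a_i$ and $w_i'\to w_i$ as $\eta\to0$.

Each $q_i$ is log-concave, so $\nu_i$ is strongly log-concave. By (K4), $\|\Sigma_i\|_{\rm op}\le1$. The identity
$$\langle Qw_i',w_i'\rangle=\int\langle Qz,z\rangle\,d\nu_i(z)-\operatorname{tr}(Q\Sigma_i)$$
now gives $G(w_i')\le\int G\,d\nu_i+\tau$. By the inequalities of Minkowski and Jensen,
$$\Big(\sum_ia_i'G(w_i')^p\Big)^{1/p}\le\|G(Z)\|_p+\tau.$$
Let $\eta\to0$. ∎

**Proof of Theorem 5.** Put $F(x,y)=\max_T|\langle Ax,y\rangle|$ and $D=M_p(T)+\tau$. We may assume $D>0$.

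*Step 1: a strongly log-concave substitute for $X$.* If $X=g$, let $Z=g$ and $\beta=1$. If $X=\varepsilon$, let $Z$ be $g$ conditioned to lie in $[-1,1]^d$, and let $\beta=\mathbb E|Z_1|$, a universal constant. In both cases $Z$ is centered and strongly log-concave, and
$$\beta X\preceq_{\rm cx}Z\preceq_{\rm cx}X.\tag{13}$$
In the Rademacher case, the first relation follows by conditioning on the signs of the coordinates. The second follows by rounding each coordinate $Z_i$ independently to $\pm1$ with conditional mean $Z_i$.

Let $Z'$ be an independent copy of $Z$. Since $F^p$ is separately convex, (13) gives $\|F(Z,Z')\|_p\le M_p(T)$.

*Step 2: arbitrary couplings.* Let $Y,Y'$ each have the law of $Z$, with any joint distribution. For convex $f$ on $\mathbb R^{2d}$,
$$\mathbb Ef\big(\tfrac12Y,\tfrac12Y'\big)\le\tfrac12\mathbb Ef(Y,0)+\tfrac12\mathbb Ef(0,Y')\le\mathbb Ef(Z,Z').$$
Thus $\frac12(Y,Y')\preceq_{\rm cx}(Z,Z')$. Apply Lemma 10 in $\mathbb R^{2d}$ to the matrices $\begin{pmatrix}0&0\\A&0\end{pmatrix}$, $A\in T$. This yields
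$$\|F(Y,Y')\|_p\le4D.\tag{14}$$

*Step 3: duality.* Let $a(x)=\frac12\tau^p|x|^{2p}$. The cost $C(x,y)=a(x)+a(y)-F(x,y)^p$ is continuous and nonnegative. By (K5) and (14), there are continuous functions $f=a-\varphi$ and $h=a-\psi$, bounded below, such that
$$F(x,y)^p\le f(x)+h(y)\ \text{ for all }x,y,\qquad\mathbb Ef(Z)+\mathbb Eh(Z)\le(5D)^p.$$
Since $\inf f+\inf h\ge0$, we can add opposite constants to $f$ and $h$ to make both nonnegative.

Let $E=\{x:f(x)+h(x)\le(50D)^p\}$. Then $\mathbb P(Z\notin E)\le10^{-p}$, and $F\le100D$ on $E\times E$.

Let $K$ be the closed absolutely convex hull of $E$. Since $F$ is a seminorm in each variable, $F\le100D$ on $K\times K$. The set $K$ has positive volume, so its gauge is $\|\cdot\|_V$ for the bounded symmetric polar set $V=K^\circ$. By homogeneity,
$$F(x,y)\le100D\,\|x\|_V\|y\|_V .$$
By (K4) and $10^p-1\ge9^p$, we have $\mathbb P(\|Z\|_V>t)\le e^{-pt}$ for $t\ge1$. Hence $\mathbb E\|Z\|_V^p\le2^p$. By (13), the set $U=\frac\beta2V$ has the required properties. ∎

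## 6. Proofs of the main results

We need the linear counterpart of Theorem 2, which follows from (K2) and (K3).

**Lemma 11.** *If $\mathbb E\|X\|_U^p\le1$, there are vectors $u_k$ with $\|u_k\|_{(p_k)}\le1$ such that $\|x\|_U\le L[x]$ for all $x$.*

*Proof.* A bounded set in a finite-dimensional space lies in twice the absolutely convex hull of a finite subset. To see this, take a $\frac12$-net for the gauge of its closed absolutely convex hull. So we may assume that $U$ is finite.

Apply (K2) to $U$, writing $u=v+z$ with approximations $v_n$. Let $m$ be the largest integer with $2^m\le p$. Then
$$\|\langle v_m,X\rangle\|_p\le1+|z|_1+L\sqrt p\,|v-v_m|\le L.$$
By (K3), $v_m=v'+z'$ with $2^{m/2}|v'|+|z'|_1\le L$, where $v'$ depends only on $v_m$. Thus
$$u=v'+\sum_{n\ge m}(v_{n+1}-v_n)+(z+z'),\qquad\|v'\|_{(2^m)}+\sum_{n\ge m}\|v_{n+1}-v_n\|_{(2^n)}\le L.$$
Apply Lemma 7, putting the differences $v_{n+1}-v_n$ at level $n$ and the vectors $v'$ at level $m$. Each level has at most $N_n^3+N_n\le N_{n+3}$ elements. We obtain
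$$|\langle u,x\rangle|\le L\sup_k|\langle u_k,x\rangle|+|z+z'|_1|x|_\infty .$$
Finally, $|z+z'|_1\le L$, and $z+z'=0$ if $X=g$. ∎

**Proof of Theorem 2.** If (3) holds, then
$$\sup_{A\in T}|\langle AX,X'\rangle|\le M\Big(\sup_k|\langle B_kX,X'\rangle|+[X][X']\Big).$$
By (K1) and Lemma 6, $M_p(T)\le LM$. So $M_p(T)\le L\Gamma_p(T)$.

For the converse, note that the matrices of the form (3), for fixed $M$ and a fixed certificate, form an absolutely convex set. As in Lemma 11, we may therefore assume that $T$ is finite. Take the maps $H_n$ of Theorem 4 and set
$$T_1=\Big\{\sum_nH_n(A):A\in T\Big\},\qquad T_2=\Big\{A-\sum_nH_n(A):A\in T\Big\}.\tag{15}$$
By Lemma 7, there are matrices $B_k$ with $\|B_k\|_{(p_k)}\le1$ such that $T_1$ lies in $LM_p(T)$ times their absolutely convex hull. The first part of the proof gives $M_p(T_1)\le LM_p(T)$.

Since $T_2\subset T-T_1$, we get $M_p(T_2)\le LM_p(T)$. By Theorem 4, the matrices in $T_2$ also have trace norm at most $LM_p(T)$. Theorem 5 applied to $T_2$ now provides $U$ such that
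$$\mathbb E\|X\|_U^p\le1,\qquad T_2\subset LM_p(T)\,\mathcal P(U).\tag{16}$$
Lemma 11 supplies the vectors $u_k$. Since $T\subset T_1+T_2$, (3) holds with $M=LM_p(T)$. ∎

**Proof of Theorem 1.** The upper bound on $S(T)$ follows from (1) and (2).

Both sides are invariant under translation of $T$, so assume $0\in T$. By symmetry, $M_1(T)\le2S(T)$.

Suppose first that $T$ is finite, and use (15) with $p=1$. By (16), $T_2\subset\mathcal P(U')$ for a dilate $U'$ of $U$ with $w(U')^2\le LS(T)$.

The partial sums $\sum_{j<n}H_j(A)$ take at most $\prod_{j<n}N_{j+3}\le N_{n+3}$ values. Let $S_{n+3}$ be the set of these values, and let $S_0=S_1=S_2=\{0\}$. In either norm, the distance from $\sum_jH_j(A)$ to $S_{n+3}$ is at most $\sum_{j\ge n}\|H_j(A)\|$. Interchanging the sums gives
$$\gamma_2(T_1,\mathrm{HS})+\gamma_1(T_1,\mathrm{op})\le L\max_{A\in T}\sum_j\|H_j(A)\|_{(2^j)}\le LS(T).$$

For bounded $T$, apply this to a finite $\eta$-net of $T$ in operator norm containing $0$. With $B_2$ the Euclidean unit ball,
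$$\mathcal P(U')+\{A:\|A\|_{\rm op}\le\eta\}\subset\mathcal P(U'+\sqrt\eta\,B_2).$$
Let $\eta\to0$. ∎

**Proof of Corollary 3.** By scaling, assume $\alpha=1$. Let $T=\{(\varphi(a_{ij}))_{ij}:\|\varphi\|_*\le1\}$, which we may assume is not $\{0\}$. By Theorem 2 with $X=g$, there is a representation (3) with $M\le LM_p(T)$. Put $Y_k=\langle B_k\xi,\xi\rangle-\mathbb E\langle B_k\xi,\xi\rangle$. Then
$$\sup_{A\in T}\big|\langle A\xi,\xi\rangle-\mathbb E\langle A\xi,\xi\rangle\big|\le M\Big(\sup_k|Y_k|+[\xi]^2+\mathbb E[\xi]^2\Big).$$
Taking $B=uu^{\mathsf T}$ in (4) gives
$$\|\langle u,\xi\rangle\|_q^2\le\|\langle u,\xi\rangle^2\|_q\le3q|u|^2.$$
So (4) and Lemma 6 yield $\|\sup_k|Y_k|\|_p\le L$ and $\|[\xi]\|_{2p}\le L$. This proves the first claim. If $|\xi|_\infty\le1$, the same argument applies with $X=\varepsilon$. ∎

## 7. Infinite dimension

Let $T$ be a countable set of Hilbert–Schmidt operators on $\ell_2$. Define $M_p(T)$ and $\Gamma_p(T)$ as before, with $x,y\in\ell_2$ in (3). Theorem 2 remains true, for the following reason.

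Let $P_d$ be the projection on the first $d$ coordinates. By conditional Jensen and Fatou's lemma, $M_p(T)=\sup_dM_p(P_dTP_d)$. Compressing a representation (3) by $P_d$ therefore gives $M_p(T)\le L\Gamma_p(T)$.

Conversely, if $M_p(T)<\infty$, take representations (3) of the sets $P_dTP_d$ with the common value $M=LM_p(T)$. Pass to weak limits of $B_k,u_k,\lambda_k,R$ along a free ultrafilter in $d$. We have $\|B_k\|_{\rm HS},|u_k|\le p_k^{-1/2}\to0$, uniformly in $d$. So the limit commutes with the sum and the supremum over $k$, and (3) holds for $T$.

By moment comparison for chaos and the Paley–Zygmund inequality [dPG], the process is almost surely bounded exactly when $M_1(T)<\infty$. Hence *a Gaussian or Rademacher chaos process of order two is almost surely bounded if and only if $\Gamma_1(T)<\infty$.*

The corresponding problem for chaos of order three and higher is not addressed here.
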